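# Gravitational Collapse and the Extension of Spacetime through Singularities

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We find exactly how regular the metric can be at the naked singularity of spherical dust collapse. For generic smooth data, spacetime extends through the singular point with a metric of Hölder class $C^{0,2/7}$, which obeys the dominant and strong energy conditions and has square integrable curvature. No extension, with or without symmetry, has a larger exponent. For the non-generic density profiles no positive exponent is possible. The upper bounds follow from a general theorem, which proves Tipler's expectation for Hölder metrics: a globally hyperbolic spacetime has no Hölder continuous extension if all its incomplete timelike geodesics end in strong curvature singularities.

## 1. Introduction

A spherical cloud of dust released from rest collapses to a singularity, and light may escape from the point where the singularity first forms [1]. The outcome, as reviewed by Singh [2], is decided by the initial density near the center,
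$$\rho(R)=\rho_0+\tfrac12\rho_2R^2+\tfrac16\rho_3R^3+\dots,\qquad \rho_0>0, \tag{1}$$
which is taken to be non-increasing. In the generic case $\rho_2<0$ the singularity is at least locally naked. If $\rho_2=0$ it is naked only when $|\rho_3|$ is large enough.

How much this matters for cosmic censorship depends on whether spacetime really ends there. The usual test is due to Tipler [3]. A singularity is *strong* along a timelike geodesic if every volume spanned by three vorticity-free Jacobi fields orthogonal to the geodesic tends to zero. Variants of the definition are given in [4, 5]. Strong singularities are expected to forbid an extension of the metric, while weak ones may allow it. The lack of a proof is pointed out in Section 2.5 of [2].

For dust, the test does not even give a clear verdict. The generic singularity is weak along radial light rays [6] but strong along the central world line [7]. It has often been regarded as inextendible [7, 8]. On the other hand, Nolan and Ori showed that strength does not automatically exclude a continuous metric, and Ori gave a toy example ([5, 9]; see the account in [10]).

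Rigorous results for rough extensions without symmetry began with Sbierski's theorem that the Schwarzschild spacetime has no continuous extension [11]. There are now similar theorems for some warped-product and Vaidya spacetimes [10, 12], and a holonomy obstruction to Lipschitz extensions [13]. Two results are closest to ours. Galloway, Ling and Sbierski [14] showed that if a globally hyperbolic spacetime has a continuous extension, then a timelike geodesic reaches its boundary. Their theorem says nothing about curvature along that geodesic. Le [15] used volumes of causal diamonds to obtain inextendibility criteria under extra causal assumptions, and excluded strongly causal Lipschitz extensions of Christodoulou's scalar field singularity. For dust, Smith [16] has recently continued solutions through shell-crossings, but the central singularity remains in his developments.

We use the following terms. The spacetime $(M,g)$ is four-dimensional and globally hyperbolic, with $g$ at least $C^2$. Let $\Gamma$ be a future-inextendible timelike curve. An *extension through the end of* $\Gamma$ is a connected smooth four-manifold with a continuous Lorentzian metric, which contains $(M,g)$ as an open submanifold and in which $\Gamma$ has an endpoint $p$. The extension has *exponent* $\alpha\in(0,1]$ if, in a chart around $p$,
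$$|g_{ab}(x)-g_{ab}(p)|\le C|x-p|^\alpha .$$
Every $C^{0,\alpha}$ metric has this property. No symmetry, field equation or causality condition is imposed on the extension. The letters $C$ and $c$ denote positive constants.

Our first result settles the dust problem in the Hölder scale.

- **Theorem 1.** *Let $M$ be the Cauchy development of an asymptotically flat dust cloud starting from rest with the non-increasing density (1), and let $\Gamma$ be the central world line.*

  *(a) If $\rho_2<0$ and the data are smooth, there is a $C^{0,2/7}$ extension through the end of $\Gamma$. Its metric lies in $W^{2,2}_{\rm loc}$. Away from the single point $p$, it is smooth and obeys the dominant and strong energy conditions.*

  *(b) If $\rho_2<0$, no extension through the end of $\Gamma$ has exponent $\alpha>2/7$.*

  *(c) If $\rho_2=0$, no such extension has a positive exponent.*

In (a), smoothness means that $\rho$ is a smooth function of $R^2$. Parts (b) and (c) also allow odd terms such as $\rho_3$, for which the metric is still $C^2$ at the center. They follow from a theorem that involves no symmetry and no choice of matter.

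- **Theorem 2.** *Suppose $M$ has an extension of exponent $\alpha>0$ through the end of $\Gamma$. Assume that either (i) $\Gamma$ is $C^1$ and timelike up to and including $p$, or (ii) for some Cauchy surface $\Sigma$, the point $p$ is not a limit point of $J^-(\Gamma)\cap\Sigma$. Consider the timelike geodesics $\gamma(s)$ in $I^-(\Gamma)$ which tend to $p$ as an affine parameter $s$ decreases to $0$.*

  *(a) There is such a geodesic along which the singularity is not strong.*

  *(b) If ${\rm Ric}(v,v)\ge0$ for all timelike $v$, there is such a geodesic with*
  $$\int_0 s^{1-\beta}\,{\rm Ric}(\gamma',\gamma')\,ds<\infty\qquad\text{for all }0<\beta<\alpha. \tag{2}$$
  *Along it, every orthogonal Jacobi field $J$ that vanishes at a small $s_1>0$ satisfies*
  $$c\,(s_1-s)|J'(s_1)|\le |J(s)|\le C\,(s_1-s)|J'(s_1)|,\qquad 0<s<s_1. \tag{3}$$

Condition (ii) holds whenever the past of the singularity meets the initial surface inside a compact set. By (3), no direction is crushed or infinitely stretched, so this geodesic is also weak in the senses of [4, 5].

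- **Corollary.** *If every incomplete timelike geodesic of a globally hyperbolic spacetime is strong at each incomplete end, the spacetime has no proper $C^{0,\alpha}$ extension for any $\alpha>0$.*

In Section 2 we construct the dust extension, and apply Theorem 2 to dust, perfect fluids and scalar fields. Section 3 proves Theorem 2 and the Corollary, independently of Section 2. The last section discusses what remains open.

## 2. Spherical Gravitational Collapse

### 2.1 Dust collapse

The Tolman-Bondi solution is
$$g=-dt^2+\frac{R'^2}{1+f}\,dr^2+R^2d\Omega^2,\qquad \dot R^2=\frac{2m}{R}+f,\qquad 4\pi\rho=\frac{m'}{R^2R'} ,$$
where $m$ and $f$ depend on $r$ alone. We take $M$ to be the domain of dependence of the initial slice in this solution. Write $R=ra$, $m=r^3\mu$ and $f=r^2k$.

For a cloud at rest with $R=r$ initially, we have $k=-2\mu$ and $\mu=\frac{4\pi}{3}(\rho_0+\frac3{10}\rho_2r^2+\dots)$. Shells do not cross, and the shell $r$ is crushed after a time $\pi/(2\sqrt{2\mu})$. Shift $t$ so that the center becomes singular at $t=0$. The singular time $t_s(r)$ then obeys
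$$t_s(0)=0,\qquad t_s'=2\kappa r+O(r^2),\qquad t_s'\ge0, \tag{4}$$
where $\kappa$ is a positive multiple of $-\rho_2$. We use only (4) and the absence of an earlier singularity. The results therefore also hold for smooth clouds with an initial velocity that have these properties.

Let $\tau=t_s(r)-t$. Near the singularity, $\tau=\int_0^a(2\mu/w+k)^{-1/2}dw$, which is $a^{3/2}$ times a smooth positive function of $(a,r)$. Inverting,
$$a=\tau^{2/3}F(\tau^{2/3},r),\qquad F(0,0)=b:=(9\mu(0)/2)^{1/3}. \tag{5}$$
Here $F$ is smooth, and for smooth data it is smooth in $r^2$. For small $r$ and $\tau$ it follows that
$$R'\asymp\tau^{2/3}+rt_s'\,\tau^{-1/3},\qquad \rho\asymp\frac1{\tau(\tau+rt_s')}, \tag{6}$$
where $\asymp$ means equality up to factors bounded above and below.

### 2.2 Coordinates at the naked singularity

Assume smooth data with $\kappa>0$, and rescale $r$ so that $t_s=r^2+O(r^4)$. The leading terms of the solution are
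$$\tau_0=r^2-t,\qquad R_0=b\,r\tau_0^{2/3},\qquad m_0=\tfrac29b^3r^3 .$$
This is Penston's self-similar Newtonian collapse [17]. The nearly Newtonian character of this singularity was used in [18]. We turn it into an exact statement about the metric. Define
$$\psi=-\frac{b^2}{12}\tau_0^{1/3}(7r^2+9t),\qquad \Phi=b^2\Big(\tau_0^{1/3}-\frac29r^2\tau_0^{-2/3}\Big).$$
Differentiation gives
$$\psi'=\dot R_0R_0',\qquad \dot R_0^2-2\dot\psi=2\Phi,\qquad \Phi'=\frac{m_0R_0'}{R_0^2},\qquad \dot R_0^2=\frac{2m_0}{R_0}. \tag{7}$$

Let $y\in\mathbb R^3$ be comoving Cartesian coordinates, with $|y|=r$. The new coordinates and their leading approximation are
$$(T,x)=\Lambda(t,y)=(t+\psi,\;ay),\qquad \Lambda_0(t,y)=(t,\;b\tau_0^{2/3}y).$$
Since $R_0'>0$, the map $\Lambda_0$ is a diffeomorphism from $\{\tau_0>0\}$ onto $\mathbb R^4$ minus the half-line $\{x=0,\ T\ge0\}$. We use $\Lambda_0$ to regard $\Phi$ and $m_0$ as functions of $(T,x)$.

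Give weight 6 to $t$ and $T$, weight 3 to $y$, and weight 7 to $x$. Then $\Lambda_0$ commutes with scaling, and $\Phi$ is homogeneous of degree 2. Put
$$\lambda=|T|^{1/6}+|x|^{1/7},\qquad \mathcal C_A=\{T<A|x|^{6/7}\}.$$
We write $h=O_*(\lambda^n)$ if $|\partial_T^i\partial_x^jh|\le C_{ij}\lambda^{n-6i-7j}$ for all $i,j$ and small $\lambda$.

To compare $\Lambda$ with $\Lambda_0$, substitute $t=\epsilon^6\hat t$ and $y=\epsilon^3\hat y$. By (5), on compact subsets of $\{\hat t<|\hat y|^2\}$,
$$\epsilon^{-4}a=b\hat\tau_0^{2/3}+O(\epsilon^4),\qquad \epsilon^{-6}T=\hat t+O(\epsilon^2),$$
together with all derivatives in $(\hat t,\hat y)$. Thus the rescalings of $\Lambda\circ\Lambda_0^{-1}$ tend smoothly to the identity on compact sets.

Each set $\mathcal C_A\cap\{\frac12\le\lambda\le2\}$ is relatively compact in the range of $\Lambda_0$. Hence, near the origin, $\Lambda\circ\Lambda_0^{-1}$ is a local diffeomorphism on $\mathcal C_3$, it changes $\lambda$ by a factor tending to one, and its image contains $\mathcal C_2$. It is also injective, since two points with the same image lie in one such compact set after rescaling. So $(T,x)$ are coordinates for the dust solution on the part of $\mathcal C_2$ near the origin.

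Let $v=\dot a\,y$, and let $\nabla$ be the $x$-gradient at fixed $t$. The inverse metric is exactly
$$g^{TT}=-(1+\dot\psi)^2+|\nabla\psi|^2+k(y\cdot\nabla\psi)^2,$$
$$g^{Ti}=-(1+\dot\psi)v^i+\nabla_i\psi+ky^i(y\cdot\nabla\psi),\qquad g^{ij}=\delta^{ij}-v^iv^j+ky^iy^j .$$
Under the substitution, $v$ and $\nabla\psi$ are of order $\epsilon$, and by (7) they differ by $O(\epsilon^5)$. Also $\dot\psi=O(\epsilon^2)$ and $ky^iy^j=O(\epsilon^6)$. Replacing $\Lambda^{-1}$ by $\Lambda_0^{-1}$ in the terms of order $\epsilon^2$ costs $O(\epsilon^4)$. The remaining identities in (7) now give, on $\mathcal C_2$,
$$g^{ab}=\eta^{ab}+H^{ab}[\Phi]+\mathcal E^{ab},\qquad \mathcal E=O_*(\lambda^3), \tag{8}$$
where $\eta$ is the Minkowski metric and
$$H^{TT}=2\Phi,\qquad H^{Ti}=0,\qquad H^{ij}=-2x^i\partial_j\Phi .$$

These coordinates cover all of $M$ near the singular point. Indeed, by (6), the curve $t=C_1r^{7/3}$ is timelike for large $C_1$ and small $r$. Followed to the past, it ends at the singularity. Its points, and later points on the same dust world lines, are therefore outside $M$. So $t<C_1r^{7/3}$ on $M$ near the singular point. After rescaling this becomes $\hat t<C_1\epsilon|\hat y|^{7/3}$, and hence $\Lambda$ maps this part of $M$ into $\mathcal C_1$.

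### 2.3 The extension

By (7), $|x|^2\partial_{|x|}\Phi=m_0$, and
$$\Delta\Phi=\frac{m_0'}{R_0^2R_0'}>0,$$
including at the center for $T<0$. For $T>0$ the potential has a point mass at $x=0$. We spread this mass out.

At $T=1$, choose a smooth function $\tilde m(|x|)$ which has positive derivative for $|x|>0$, is a multiple of $|x|^3$ near zero, and equals $m_0$ for $|x|\ge\frac14$. Define $\tilde\Phi$ by $|x|^2\partial_{|x|}\tilde\Phi=\tilde m$, with $\tilde\Phi=\Phi$ for $|x|\ge\frac14$. Extend it to all $T>0$ by homogeneity, and set $\tilde\Phi=\Phi$ for $T\le0$.

Then $\tilde\Phi$ is smooth away from the origin, is homogeneous of degree 2, and equals $\Phi$ on $\mathcal C_2$. Its Laplacian is positive and homogeneous, so
$$\Delta\tilde\Phi\ge c\lambda^{-12}. \tag{9}$$
Let $\chi$ be a smooth function of $T/|x|^{6/7}$ which equals one on $\mathcal C_1$ and zero outside $\mathcal C_{3/2}$. On a small ball $U$ around the origin define
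$$\tilde g^{ab}=\eta^{ab}+H^{ab}[\tilde\Phi]+\chi\,\mathcal E^{ab},\qquad \tilde g(0)=\eta .$$
By (8), this agrees with the dust metric on $\mathcal C_1$.

We glue $U$ to $M$ by $\Lambda$. For a small $\epsilon_1$, the map $\Lambda$ is continuous on the closed subset $M\cap\{|t|+r^2\le\epsilon_1\}$ of $M$. If $U$ is small, the image of the edge $|t|+r^2=\epsilon_1$ stays away from $U$. The identification therefore has a closed graph, and the resulting manifold is Hausdorff. The central world line ends at the origin $p$.

*Hölder continuity.* The difference $h=\tilde g-\eta$ is $O_*(\lambda^2)$, so $|h|\le C\lambda^2$ and $|\partial h|\le C\lambda^{-5}$. Take two points $z,z'$ at Euclidean distance $d$. If $d^{1/7}\le\lambda(z)/4$, then $\lambda\asymp\lambda(z)$ on the segment between them, and
$$|h(z)-h(z')|\le C\lambda(z)^{-5}d\le Cd^{2/7}.$$
Otherwise $\lambda\le Cd^{1/7}$ at both points, and the same bound follows from $|h|\le C\lambda^2$.

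*Curvature.* The set $\{\lambda\le\epsilon\}$ has volume proportional to $\epsilon^{27}$, while $|\partial^2h|^2\le C\lambda^{-24}$. The first and second derivatives are thus square integrable. They are also the weak derivatives, because almost every coordinate line misses $p$. Hence $\tilde g\in W^{2,2}(U)$, and the curvature has no distributional part at $p$.

*Energy conditions.* In the Einstein tensor, the nonlinear terms are $O(\lambda^{-10})$. Linear terms containing a $T$-derivative or $\chi\mathcal E$ are $O(\lambda^{-11})$. What remains is the static linearized Einstein tensor of
$$-(1+2\tilde\Phi)\,dT^2+(1+2R\tilde\Phi_R)\,dR^2+R^2d\Omega^2,\qquad R=|x|.$$
Its $TT$ component is $2\Delta\tilde\Phi$ and its other components vanish. Using (9),
$$G_{ab}=2\Delta\tilde\Phi\,\big(\delta_a^T\delta_b^T+O(\lambda)\big),\qquad R_{ab}=\Delta\tilde\Phi\,\big(\delta_{ab}+O(\lambda)\big).$$
For small $U$, we get $G(v,w)>0$ for all future causal $v,w$, and $R_{ab}$ is positive definite. Both energy conditions hold, and Theorem 1(a) is proved.

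### 2.4 The exponent cannot be improved

By (6), a causal curve near the singular point obeys $\tau^{2/3}|dr/dt|\le C$. For $t<0$ we have $\tau\ge|t|$, and also $\tau\ge cr^2$ if $\kappa>0$. Integrate to the past from the center and use (6) again. On $J^-(\Gamma)$, for small $|t|$, this gives
$$\kappa=0:\quad r\le C|t|^{1/3},\quad \rho\ge c\,t^{-2};\qquad\qquad \kappa>0:\quad r\le C|t|^{3/7},\quad\rho\ge c\,|t|^{-12/7}.$$
In particular $J^-(\Gamma)$ meets a late slice, and hence the initial slice, inside a compact set. So condition (ii) holds.

Suppose there is an extension of exponent $\alpha$. Let $\gamma$ be the geodesic of Theorem 2(b), with $s$ normalized to proper time. By (2) and the Cauchy-Schwarz inequality,
$$\int_0^s\sqrt{{\rm Ric}(\gamma',\gamma')}\,ds'\le C_\beta\, s^{\beta/2}\qquad(0<\beta<\alpha). \tag{10}$$
The geodesic lies in $I^-(\Gamma)$ and leaves every compact subset of $M$, so $t\to0$ along it. Since $|dt/ds|\ge1$, we have $|t|\ge s$ and
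$${\rm Ric}(\gamma',\gamma')=8\pi\rho\big((dt/ds)^2-\tfrac12\big)\ge4\pi\rho\,(dt/ds)^2 .$$
If $\kappa>0$, the left side of (10) is at least $c\int_0^{s}w^{-6/7}dw=7c\,s^{1/7}$. Thus every $\beta<\alpha$ satisfies $\beta\le2/7$, and so $\alpha\le2/7$. If $\kappa=0$, the left side is at least $c\int_0^s dw/w=\infty$, a contradiction. This proves Theorem 1(b) and (c).

### 2.5 Fluids with pressure and scalar fields

For a perfect fluid with velocity $u$ and pressure $0\le P\le\rho$, timelike vectors satisfy ${\rm Ric}(v,v)\ge4\pi\rho\,g(u,v)^2$. Consider the self-similar naked singularities of Ori and Piran [19], constructed rigorously for small sound speed in [20]. In comoving coordinates, $\rho t^2$ and the lapse are positive continuous functions of the similarity variable. That variable is bounded in the past light cone of the singular point. Condition (ii) therefore holds, and the integral in (10) diverges like $\int dt/|t|$. These singularities admit no extension of positive exponent.

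For a massless scalar field, ${\rm Ric}=8\pi\,d\phi\otimes d\phi$, and (10) says that $\phi$ has a finite limit along $\gamma$. In Christodoulou's self-similar naked singularities [21], $|\phi|$ diverges logarithmically and uniformly as the vertex is approached within its past cone. Take $M$ to be the smooth interior of this cone. Condition (ii) holds in any extension of the full spacetime, since the sections of the closed cone are compact. Again no positive exponent is possible. This may be compared with the Lipschitz result of [15].

## 3. Collapse without Symmetry

The proof of Theorem 2 uses the Lorentzian distance, because it can be estimated without differentiating the metric. We first show that maximizing geodesics near $p$ are almost straight. We then average over a family of them.

### 3.1 The past of the boundary point

This subsection adapts arguments of [11, 14]. Choose a chart with $p=0$ and $g(0)=\eta$, in which $x^0$ increases along the final part of $\Gamma$. Let $e_0,\dots,e_3$ be the coordinate basis, and let $V=\{|x^0|+\frac12|\vec x|<\epsilon\}$. For small $\epsilon$, causal vectors in $V$ satisfy $|\vec v|<2|v^0|$, and nonzero vectors with $|\vec v|\le\frac23|v^0|$ are timelike. Let $M_0$ be the component of $M\cap V$ containing the final part of $\Gamma$.

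- **Lemma 1.** *If $V$ is small and $q$ is a late point of $\Gamma$, all past-directed causal curves in $M_0$ from $q$ lie in one compact subset of $M$.*

*Proof.* In case (ii), take $V$ disjoint from $J^-(\Gamma)\cap\Sigma$, and take $q\in I^+(\Sigma)$. The curves cannot reach $\Sigma$, so they lie in the compact set $J^-(q)\cap J^+(\Sigma)$.

In case (i), fix a point $o$ of $\Gamma$ close to $p$ and then shrink $V$. We may arrange that the straight segments from $o$ to later points of $\Gamma$, and to points of $V$, are timelike. Move a point $z$ along $\Gamma$ from $o$ to $q$, and then down the given causal curve. The condition that the segment $[o,z]$ lies in $M$ holds at first and is open. While it holds, the segment lies in the compact set $J^+(o)\cap J^-(q)$, so the condition is also closed. The whole curve therefore lies in this compact set. ∎

Let $N$ be the chronological past, within $M_0$, of the final part of $\Gamma$. By Lemma 1, a past-directed timelike segment in $V$ which starts in $N$ cannot leave $M$, and so stays in $N$.

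Causal curves in $M_0$ between two given points of $N$ lie in $N$. By Lemma 1 and the shape of $V$, they stay in a compact subset of $M_0$. The limit curve theorem then shows that causal diamonds in $N$ are compact. Since $x^0$ is a time function, $N$ is globally hyperbolic. From now on, causal relations and the distance $d$ refer to $N$.

Write $Q=-\eta$. If $z_1\le z_2$, then
$$\big|d(z_1,z_2)^2-Q(z_2-z_1)\big|\le\delta\,|z_2-z_1|^2,\qquad \delta=C(|z_1|+|z_2|)^\alpha. \tag{11}$$
To see this, note that $-g$ lies between the constant forms $Q_\pm=Q\pm\delta|\cdot|^2$ along the straight segment and along every causal curve joining the points. The reverse triangle inequality for $Q_+$ gives the upper bound. If $Q_-(z_2-z_1)>0$, the segment is timelike, lies in $N$ and gives the lower bound. Otherwise the lower bound is trivial.

### 3.2 A family of almost straight geodesics

Let $B_q(\ell,\theta)$ be the closed Euclidean ball of radius $\theta\ell$ about $q-\ell e_0$. Let $\ell_0$ be small and let $q$ be a late point of $\Gamma$. For $|q|\le\ell\le\ell_0$ we have $B_q(\ell,\frac14)\subset I^-(q)$. Likewise $B_0(\ell,\frac14)\subset N$. All constants below are independent of $q$. Put
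$$B=B_q(\ell_0,\tfrac1{10}),\qquad s_q=|q|/\ell_0 .$$

- **Lemma 2.** *Let $\gamma:[0,1]\to N$ be an affinely parametrized maximizing geodesic from $q$ to a point of $B$. If $\ell_0$ is small enough, then $\gamma(s)\in B_q(s\ell_0,\frac15)$ for $s_q\le s\le1$.*

*Proof.* Let $W(s)=(q-\gamma(s))/(s\ell_0)$ and $\nu=d(\gamma(1),q)^2/\ell_0^2$. Suppose $s\ge s_q$ and $|W(s)-e_0|\le\frac15$. Take $\bar s\in[s/2,s]$, and write $W=W(s)$, $\bar W=W(\bar s)$ and $\delta=(s\ell_0)^\alpha$.

The points $q$, $\gamma(\bar s)$ and $\gamma(s)$ are within $Cs\ell_0$ of the origin. Since $\gamma$ maximizes between each pair, (11) gives
$$Q(W)=\nu+O(\delta),\qquad Q(\bar W)=\nu+O(\delta),\qquad Q(sW-\bar s\bar W)=(s-\bar s)^2\nu+O(\delta s^2).$$
Hence $Q(W,\bar W)=\nu+O(\delta)$. So $z=\bar W-W$ obeys $Q(z)=O(\delta)$ and $Q(z,W)=O(\delta)$.

Since $W$ is close to $e_0$, the form $2Q(z,W)^2/Q(W)-Q(z)$ is uniformly positive definite in $z$. Therefore $|z|\le C(s\ell_0)^{\alpha/2}$. Apply this successively for $s=1,\frac12,\frac14,\dots$. The total change in $W$ is at most $C\ell_0^{\alpha/2}$, which is below $\frac1{10}$ for small $\ell_0$. As $|W(1)-e_0|\le\frac1{10}$, the induction closes. ∎

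We now fix $\ell_0$ and recall some standard facts about globally hyperbolic spacetimes [22], whose proofs need only a $C^2$ metric. The function $\sigma=d(\cdot,q)^2$ is locally Lipschitz on $I^-(q)$. The cut locus has measure zero, and the rest of $I^-(q)$ is the diffeomorphic image of a star-shaped set under $\exp_q$. Each point $y$ off the cut locus is joined to $q$ by a unique maximizing geodesic $\gamma_y:[0,1]\to N$, without conjugate points. Its final velocity is $Y(y)=\gamma_y'(1)=-\frac12\nabla\sigma$.

On $B_q(\ell,\frac14)$ we have $0\le\sigma\le C\ell^2$. Moreover, $\sigma$ is monotone along lines in each of the four timelike directions $e_0$ and $e_0+\frac12e_i$. Integration along these lines gives
$$\int_{B_q(\ell,1/4)}|\partial\sigma|\,d^4x\le C\ell^5 . \tag{12}$$

Let $A(s)$ be the Jacobi matrix along $\gamma_y$, in a parallel orthonormal frame of the normal space, with $A(0)=0$ and $A'(0)=I$. Put $j(s)^3=\det A(s)/\det A(1)$. The map $y\mapsto\gamma_y(s)$ is injective, and its Jacobian with respect to the spacetime volume $dV$ is $s\,j(s)^3$.

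The Jacobi matrix with $L(s_1)=0$ and $L'(s_1)=-I$ is obtained by reduction of order:
$$L(s)=\hat A(s)\int_s^{s_1}\big(\hat A^{\mathsf T}\hat A\big)^{-1}ds',\qquad \hat A(s)=A(s)A(s_1)^{-1}. \tag{13}$$

Finally, let $q_n\to p$ along $\Gamma$, and suppose that data $(y_n,Y(y_n))$ of this kind, with $y_n\in B_{q_n}(\ell_0,\frac1{10})$, converge. By (11) the limiting vector is timelike. Let $\gamma$ be the geodesic with the limiting data at $s=1$. By Lemma 2 and continuous dependence, $\gamma(s)\in B_0(s\ell_0,\frac15)$ for as long as it exists in $(0,1]$. An inextendible causal geodesic cannot remain in a compact subset of $N$. So $\gamma$ exists on all of $(0,1]$, lies in $I^-(\Gamma)$ and tends to $p$. We call it a *limit geodesic*.

### 3.3 Volumes are not crushed

Take $s_1=1$ in (13), and let $h=|\det L|^{1/3}$ and $K(s)=\int_s^1j^{-2}$. Concavity of $\det^{1/3}$ on positive matrices gives $h\ge jK$. Hence $(1/K)'=(jK)^{-2}\ge h^{-2}$. For $s\le\frac12$, integration and the Cauchy-Schwarz inequality give
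$$\int_0^sh^{-2}\le\frac1{K(s)}\le\frac1{s^2}\int_s^{2s}j^2 .$$

Let $\langle\cdot\rangle$ denote the average over $y\in B$ with respect to $dV$. By Lemma 2, the image of $B$ under $y\mapsto\gamma_y(s)$ has volume at most $Cs^4$ for $s\ge s_q$. Thus $\langle j^3\rangle\le Cs^3$, and so $\langle j^2\rangle\le Cs^2$. It follows that
$$\Big\langle\frac1s\int_0^sh^{-2}\Big\rangle\le C,\qquad s_q\le s\le\tfrac12. \tag{14}$$

Regard these averages as probability measures on the data $(y,Y)\in TN$. The base points stay in a compact set, and $\langle|Y|\rangle\le C$ by (12). The measures are therefore tight, and a subsequence converges weakly as $q\to p$. Every point in the support of the limit measure defines a limit geodesic.

The function $h$ depends only on the data $(y,Y)$. For $0<s_0<s$, the quantity $\int_{s_0}^sh^{-2}$ is lower semicontinuous on the open set of timelike data whose geodesics exist down to $s_0$. Define it to be zero elsewhere. The bound (14) for this truncated integral then passes to the limit measure. Letting $s_0\to0$, we obtain (14) for the limit measure and every $s\in(0,\frac12]$.

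By Fatou's lemma, almost every limit geodesic satisfies
$$\liminf_{s\to0}\frac1s\int_0^sh^{-2}<\infty .$$
On such a geodesic $h$ does not tend to zero. The columns of $L$ are vorticity-free Jacobi fields, since they vanish at a common point, and they span the volume $h^3$. This proves Theorem 2(a).

For the Corollary, take a boundary point $z$ of $M$ in an extension, and a point $z'$ slightly below it on a timelike coordinate line. If $z'\in M$, follow the segment from $z'$ to $z$. Otherwise, follow the segment to $z'$ from a point of $M$ close to $z$. In either case a timelike segment leaves $M$ at a first point, as in [11]. After reversing time if necessary, condition (i) holds there. Theorem 2(a) then gives an incomplete timelike geodesic which is not strong.

### 3.4 The rate of focusing

Assume now that ${\rm Ric}\ge0$ on timelike vectors. We integrate the d'Alembert comparison inequality against a cutoff function, and then transfer the estimate to individual geodesics. The comparison inequality is known, also across the cut locus [23]. The way we use it is modelled on the Riemannian work of Cheeger and Colding [24].

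Let $S=sA'A^{-1}-I$, which is symmetric, and let $D=-{\rm tr}\,S$. Both vanish in flat space. The quantity $D$ is unchanged by rescaling $s$, so it is a function of position, and ${\rm div}\,Y=4-D$. The Raychaudhuri equation reads
$$(sD)'=E,\qquad E:=|S|^2+s^2\,{\rm Ric}(\gamma',\gamma')\ge0 . \tag{15}$$
Hence $D\ge0$. Since $\big(\ln (j^3/s^3)\big)'=-D/s$ and $j(1)=1$, we also have $j(s)\ge s$.

- **Lemma 3.** *For $|q|\le\ell\le\ell_0$, $\displaystyle\int_{B_q(\ell,1/5)}D\,dV\le C\ell^{4+\alpha}$.*

*Proof.* Take a smooth $\varphi\ge0$ supported in $B_q(\ell,\frac14)$ and equal to one on $B_q(\ell,\frac15)$, with $|\partial^i\varphi|\le C\ell^{-i}$ for $i\le2$. Use geodesic polar coordinates about $q$, with proper time $u$ and volume density $\mathcal J$. Then
$$\partial_u(u\varphi\mathcal J)=\big(Y\varphi+(4-D)\varphi\big)\mathcal J .$$
Integrate along each geodesic, stopping at its cut point if it has one, and then over directions. The boundary terms are nonnegative, so
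$$\int D\varphi\,dV\le\int(Y\varphi+4\varphi)\,dV .$$
On the support of $\varphi$ we have $g-\eta=O(\ell^\alpha)$. By (12) and an integration by parts,
$$\int Y\varphi\,dV=-\frac12\int\eta^{ab}\partial_a\sigma\,\partial_b\varphi\,d^4x+O(\ell^{4+\alpha})=\frac12\int\sigma\,\Box_\eta\varphi\,d^4x+O(\ell^{4+\alpha}).$$
By (11) we may replace $\sigma$ by $Q(x-q)$, with an error of the same order. Since $\Box_\eta Q=-8$, the result is $-4\int\varphi\,d^4x+O(\ell^{4+\alpha})$. This cancels $4\int\varphi\,dV$ up to $O(\ell^{4+\alpha})$. ∎

The Jacobian of $y\mapsto\gamma_y(s)$ is at least $s^4$. Lemmas 2 and 3 therefore give
$$\langle D(\gamma_y(s))\rangle\le Cs^\alpha,\qquad s_q\le s\le1 .$$
Multiply by $w(s)=s^{-1-\alpha}(1-\ln s)^{-2}$ and integrate, noting that $\int_0^1ws^\alpha ds=1$. Together with (12), this shows that for each $q$ there is a point $y\in B$, off the cut locus, with
$$|Y(y)|+\int_{s_q}^1w(s)\,D(\gamma_y(s))\,ds\le C .$$
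For $0<\beta<\alpha$ we have $s^{-1-\beta}\le C_\beta w$. Insert $D=s^{-1}\int_0^sE$ from (15) and exchange the order of integration. This yields
$$\int_{s_q}^{1/2}s^{-1-\beta}\Big(|S|^2+s^2\,{\rm Ric}(\gamma',\gamma')\Big)ds\le C_\beta . \tag{16}$$

By the Cauchy-Schwarz inequality, (16) implies $\int_{s_q}^{1/2}|S|\,ds/s\le C$. The matrix $Z=s_1\hat A/s$ solves $Z'=(S/s)Z$ with $Z(s_1)=I$. By Gronwall's inequality, $Z$ and $Z^{-1}$ are uniformly bounded for $s_q\le s\le s_1\le\frac12$.

The singular values of $\hat A$ are thus comparable to $s/s_1$. The integral in (13) is a positive matrix whose eigenvalues are comparable to $s_1(s_1-s)/s$. So all singular values of $L(s)$ are comparable to $s_1-s$. This is (3) along $\gamma_y$, for $s\ge s_q$.

The chosen data $(y,Y(y))$ lie in a compact set. As $q\to p$, a subsequence therefore converges to the data of a limit geodesic, while $s_q\to0$. The bound (3) passes to the limit by continuous dependence, and (2) follows from (16) by Fatou's lemma. This completes the proof of Theorem 2.

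## 4. Discussion

The coefficient $\rho_2$, which decides whether dust collapse is generically naked, also decides whether the metric has a Hölder continuation. For smooth data with $\rho_2<0$, the best exponent is exactly $2/7$, whatever the rest of the profile. When $\rho_2=0$ there is no Hölder continuation, whether the singularity is naked or covered. The number $2/7$ has a simple origin. At the singular time the density behaves as $R^{-12/7}$, so the ratio $2m/R$ vanishes as $R^{2/7}$. Theorem 1(b) shows that no choice of extension can hide this term.

The results also clarify how Tipler's test should be read. Strength along *all* incomplete timelike geodesics forbids a Hölder extension, and no energy condition is needed for this. Strength along *one* geodesic does not. On the central world line of the generic cloud, the Jacobi fields behave as $|t|^{2/3}$ and $|t|^{1/3}$, so all volumes are crushed [7]. Yet the metric extends. The same example shows that, at $\alpha=2/7$, the range of $\beta$ in (2) cannot be extended above $\alpha$.

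Two limitations remain. First, we have not excluded extensions that are merely continuous, because Lemma 2 needs a summable rate of approach to the flat metric. Second, the extension of Section 2.3 is local, and is known to be exact dust only in $\mathcal C_1$. The rest of it lies to the future of $p$, where the matter has stresses whose ratio to the density vanishes at $p$. We have not derived these stresses from an equation of state, and the free function $\tilde m$ gives infinitely many continuations. The energy conditions therefore allow spacetime to continue through the generic naked singularity, but they do not determine how.
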